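\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[A Cobham theorem for Mahler equations]{A Cobham theorem for Mahler
  equations in Pisot and substitutive numerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
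\keywords{Mahler equations; Cobham's theorem; Zeckendorf numeration; Pisot
  numerations; substitutions}
\subjclass[2020]{11B85, 39A06, 68Q45}

\begin{abstract}
  Carton and Yassawi introduced Mahler equations for the Zeckendorf
  numeration~Z, and asked which power series are both $k$-Mahler and
  Z-Mahler. We show that, over any field, these are exactly the rational
  series whose poles are roots of unity. More generally, a series which
  satisfies Mahler equations in two Pisot numerations with multiplicatively
  independent Pisot numbers is rational. This extends the theorem of
  Adamczewski and Bell beyond integer bases. The same holds for numerations
  defined by primitive substitutions, and irrational solutions attached to
  any number of pairwise independent numerations are linearly independent
  over the rational functions. The solutions are not assumed to be regular.
  We also show that in characteristic zero an irrational solution is never
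  D-finite.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Cobham's theorem \cite{Cobham} says that two multiplicatively independent
bases share no automatic sequences except the eventually periodic ones. It
has been generalised in two directions: by changing the numeration, and by
enlarging the class of sequences.

In the first direction, B\`es \cite{Bes} proved the theorem for Pisot
numerations. Durand proved it for primitive substitutions \cite{Durand-1998}
and later for all substitutions \cite{Durand-2011}. These results concern
sequences with finitely many values.

In the second direction, Bell \cite{Bell} proved it for regular sequences,
those computed by weighted automata. The generating series of a $k$-regular
sequence is \emph{$k$-Mahler}, that is, it satisfies an equation
\begin{equation}\label{eq:Mahler}
  \sum_{i=0}^d A_i(x)\,\Phi^i(f)=0,
\end{equation}
where the $A_i$ are polynomials, not all zero, and $\Phi(f)=f(x^k)$. Loxton
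and van der Poorten conjectured that a series which is Mahler in two
multiplicatively independent bases is rational. Adamczewski and Bell
\cite{AB} proved this in characteristic zero, and Sch\"afke and Singer
\cite{SS} gave a second proof. The conclusion has since been strengthened to
algebraic independence and linear disjointness \cite{ADHW,AF-disjoint}.
These results concern integer bases, although Mahler's method in several
variables also yields independence results for the generating series of
certain morphic words~\cite{AF-II}.

The work of Carton and Yassawi \cite{CY} makes it possible to ask for both
generalisations at once. Given a Pisot numeration~$U$, let $\phi(t)$ be the
integer obtained by appending a zero to the greedy expansion of~$t$, and set
\begin{equation}\label{eq:Phi}
  \Phi\Bigl(\sum_{t\ge0} f_t x^t\Bigr) := \sum_{t\ge0} f_t x^{\phi(t)} .
\end{equation}
A solution of~\eqref{eq:Mahler} for this operator is called
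\emph{$U$-Mahler}. (Should $\phi$ fail to be injective, we require
$A_0\neq0$.) For the Zeckendorf numeration~Z, Carton and Yassawi show that
Z-regular series are Z-Mahler and that the converse fails. They end by asking
which series are both $k$-Mahler and Z-Mahler. We prove the theorem of
Adamczewski and Bell for all Pisot numerations, and we answer this question.

\begin{theorem}\label{thm:Pisot}
  Let $K$ be a field, and let $U$ and $V$ be Pisot numerations whose Pisot
  numbers are multiplicatively independent. If $f\in K[[x]]$ is both
  $U$-Mahler and $V$-Mahler, then $f$ is rational.
\end{theorem}

\begin{theorem}\label{thm:kZ}
  Let $K$ be a field and let $k\ge2$. A series $f\in K[[x]]$ is both
  $k$-Mahler and Z-Mahler if and only if it is rational and all its poles
  are roots of unity.
\end{theorem}

The Pisot condition turns out to be unnecessary. In
Section~\ref{sec:dilations} we define a class of maps $\phi:\N\to\N$, called
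\emph{dilations}, each of which has a \emph{ratio} $\lambda>1$. It contains
the maps coming from Pisot numerations, and those coming from the
Dumont--Thomas numeration \cite{DT} of any primitive substitution.
Equations \eqref{eq:Mahler} and~\eqref{eq:Phi} then define
\emph{$\phi$-Mahler} series. Our main theorem reads as follows.

\begin{theorem}\label{thm:main}
  Let $K$ be a field, and let $\phi_1,\dots,\phi_s$ be dilations with
  pairwise multiplicatively independent ratios. For each~$i$, let
  $f_i\in K[[x]]$ be a $\phi_i$-Mahler series which is not rational. Then
  $1,f_1,\dots,f_s$ are linearly independent over~$K(x)$.
\end{theorem}

Theorem~\ref{thm:Pisot} follows by taking $s=2$ and $f_1=f_2$. Our method
also extends a theorem of B\'ezivin \cite{Bezivin} for integer bases. Recall
that a series is \emph{D-finite} if it satisfies a non-trivial linear
differential equation with polynomial coefficients.

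\begin{theorem}\label{thm:Dfinite}
  Let $K$ have characteristic zero and let $\phi$ be a dilation. A D-finite
  $\phi$-Mahler series is rational. In particular, a $\phi$-Mahler series is
  either rational or transcendental over~$K(x)$.
\end{theorem}

The proofs in \cite{AB,SS} use the fact that $f(x)\mapsto f(x^k)$ is a ring
morphism which preserves rational functions, and that two such morphisms
commute. All of this fails for~Z. There we have $\Phi(x)=x^2$ but
$\Phi(x^2)=x^3$, and the coefficients of $\Phi(1/(1-x))$ form the Fibonacci
word. So there is no difference field to work in, and we argue directly on
the coefficients, in three steps.

First, a dilation cuts $\N$ into tiles of length about~$\lambda^j$. The
blocks of coefficients of a Mahler series on these tiles span a space of
dimension only~$O(j)$, whether or not the series is regular. Second, by
Baker's theorem, the tiles of two independent dilations overlap in many more
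ways than spaces of such small dimension can accommodate. This forces the
coefficients to satisfy linear recurrences of bounded order on long
intervals. Third, although $\Phi$ destroys linear recurrences, we show that
the equation carries these particular ones from each scale to the next, and
then that they cover all large integers. As in the usual proofs of Cobham's
theorem, we finish by using the density of the ratios of powers of the bases
and by gluing local information along overlapping intervals; see in
particular Krebs~\cite{Krebs}. For an earlier use of Baker's theorem to
compare two numerations, see Stewart~\cite{Stewart}.

In Section~\ref{sec:one} we define dilations, show that Pisot numerations
provide examples, and carry out the first step. Section~\ref{sec:several}
contains the other two steps and the proof of Theorem~\ref{thm:main}. In
Section~\ref{sec:rational} we prove Theorems \ref{thm:kZ}
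and~\ref{thm:Dfinite}. Some questions that remain are collected in the
conclusion.

\section{Mahler equations and dilations}\label{sec:one}

\subsection{Basic notation}\label{sec:notation}

Throughout, $K$ is a field. Intervals are intervals of integers, unless they
are said to be real. We write $g[t]$ for the $t$-th term of a sequence
$g\in K^{\Z}$, and we let Laurent polynomials act on $K^{\Z}$ by
$(xg)[t]:=g[t-1]$. A power series is identified with its sequence of
coefficients, extended by zero to negative indices. For $g\in K^\Z$ we set
$g^+:=\sum_{t\ge0}g[t]x^t$, and $\Phi^i g$ means $\Phi^i(g^+)$.

A sequence $h\in K^{\Z}$ has \emph{order at most~$D$} if $Qh=0$ for a
non-zero polynomial~$Q$ of degree at most~$D$. A series is rational exactly
when it differs by a polynomial from some~$h^+$ with $h$ of finite order. We
say that $g$ has \emph{order at most $D$ on an interval} if it agrees there
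with a sequence of order at most~$D$. Since a linear recurrence with constant
coefficients can be run in both directions, we have the following facts.
\begin{itemize}
\item[(R1)] A sequence of order at most $D$ which vanishes at $D$ consecutive
  integers is zero. Hence two sequences of order at most $D$ which agree at
  $2D$ consecutive integers are equal.
\item[(R2)] If $Q\ne0$ has degree at most $D$ and $Qg$ vanishes on $[p,q)$,
  then $g$ agrees on $[p,q-D)$ with a sequence $h$ such that $Qh=0$.
\end{itemize}
A series $f$ is \emph{locally of order~$D$} if, for each~$L$, every
sufficiently long interval of~$\N$ contains a subinterval of length~$L$ on
which $f$ has order at most~$D$. This is much weaker than rationality, as the
series $\sum_n x^{2^n}$ shows.

\subsection{Dilations}\label{sec:dilations}

We refer to \cite{Queffelec} for standard facts on substitutions. Let
$\sigma$ be a primitive substitution on a finite alphabet~$\cA$, with Perron
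eigenvalue $\lambda>1$ and with a fixed point $w=w_0w_1\cdots$. The word $w$
is uniformly recurrent: each of its factors occurs in all its sufficiently
long factors. Let $\ell:\cA\to\Z_{\ge1}$ be any map, extended additively to
words. Set
\[
  \ell_j(u):=\ell(\sigma^j(u)) \quad\text{and}\quad
  T_j(n):=\ell_j(w_{[0,n)}).
\]
The interval $[T_j(n),T_j(n+1))$ is the $n$-th \emph{tile of level~$j$}, and
its \emph{type} is the letter~$w_n$. The tiles of each level partition~$\N$.
For an interval $J=[m,m')$ of indices, we write
\[
  J_j:=[T_j(m),T_j(m'))
\]
for the union of the corresponding tiles of level~$j$.

\begin{definition}\label{def:dilation}
  A map $\phi:\N\to\N$ is a \emph{dilation of ratio~$\lambda$} if there are
  $\sigma$, $w$ and~$\ell$ as above, and an integer valued function~$c$, such
  that
  \[
    \phi(T_0(n)+y)=T_1(n)+c(w_n,y)
    \qquad\text{for $n\ge0$ and $0\le y<\ell(w_n)$.}
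  \]
  A series is \emph{$\phi$-Mahler} if it satisfies~\eqref{eq:Mahler}, with
  $\Phi$ as in~\eqref{eq:Phi}, where the $A_i\in K[x]$ are not all zero, and
  where $A_0\ne0$ if $\phi$ is not injective.
\end{definition}

\begin{example}\label{ex:DT}
  Taking $\ell=1$ and $c=0$ gives the injective map
  \[
    \pi(n):=|\sigma(w_{[0,n)})|,
  \]
  which appends a zero in the Dumont--Thomas numeration of~$\sigma$. For
  $a\mapsto a^k$ it is multiplication by~$k$. For $a\mapsto ab$,
  $b\mapsto a$ its values are $0,2,3,5,7,8,\dots$, and it is the map that
  defines Z-Mahler equations in~\cite{CY}.
\end{example}

The eigenvalue $\lambda$ is simple and strictly dominant. So there are
positive numbers $\kappa(a)\in\Q(\lambda)$ and $\varepsilon>0$ such that
\begin{equation}\label{eq:PF}
  \ell_j(a)=\kappa(a)\lambda^j\bigl(1+O(\lambda^{-\varepsilon j})\bigr).
\end{equation}
Extend $\kappa$ additively to words. By positivity, \eqref{eq:PF} then holds
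uniformly for all non-empty words. Set $\tau(n):=\kappa(w_{[0,n)})$. With
$\pi$ as in Example~\ref{ex:DT}, we have
\begin{equation}\label{eq:tau}
  T_j(\pi(n))=T_{j+1}(n),\qquad \tau(\pi(n))=\lambda\tau(n),\qquad
  T_j(n)\sim\lambda^j\tau(n).
\end{equation}
The last relation is for fixed $j$ and $n\to\infty$. It holds because the
letters of~$w$ have frequencies, and these form an eigenvector for~$\lambda$.

\subsection{From Pisot numerations to dilations}

A \emph{Pisot numeration} is an increasing sequence of integers
$U=(u_n)_{n\ge0}$, with $u_0=1$, which satisfies the recurrence given by the
minimal polynomial of a Pisot number~$\beta$. The other initial values are
arbitrary. If $t=\sum_i b_iu_i$ is the greedy expansion of~$t$, then
$\phi(t)=\sum_ib_iu_{i+1}$. The next proof uses the classical
$\beta$-substitution, see~\cite{Fabre}; the weights $\ell$ are there to
absorb the initial values.

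\begin{proposition}\label{prop:Pisot}
  The map $\phi$ of a Pisot numeration is a dilation of ratio~$\beta$.
\end{proposition}
\begin{proof}
  For real $r\in(0,1]$, set $d(r):=\lceil\beta r\rceil-1$ and
  $r':=\beta r-d(r)\in(0,1]$. Let $\cA$ be the orbit of~$1$ under
  $r\mapsto r'$. Its elements lie in $\Z[\beta]$ and have bounded conjugates,
  so $\cA$ is finite. Let $\sigma(r)$ be the word made of $d(r)$ copies of
  the letter~$1$ followed by the letter~$r'$. Every letter is reached
  from~$1$. The letter $1$ is reached from every letter, since $d(r)=0$
  implies $r'=\beta r$. Finally $\sigma(1)$ starts with~$1$. So $\sigma$ is
  primitive, and it has a fixed point $w$ starting with~$1$. Its Perron
  eigenvalue is~$\beta$, because $d(r)+r'=\beta r$.

  Let $\psi:\Z[\beta]\to\Z$ be the additive map with $\psi(\beta^n)=u_n$ for
  all~$n$. As $\beta$ is Pisot, there is $\gamma>0$ such that
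  $\psi(r\beta^n)=\gamma r\beta^n+o(1)$ for each $r\in\cA$. Fix $N$ such that
  $0<\psi(r\beta^n)\le u_n$ for all $r\in\cA$ and $n\ge N$, and set
  $\ell(r):=\psi(r\beta^N)$. Then $\ell_j(r)=\psi(r\beta^{N+j})\le u_{N+j}$,
  with equality if $r=1$.

  We claim that if $a$ is a letter and $pa$ is a prefix of~$\sigma^j(r)$,
  then
  \[
    \phi(\ell(p)+y)=\ell_1(p)+\phi(y)\qquad\text{for } 0\le y<\ell(a).
  \]
  This is clear for $j=0$. If $pa$ is a prefix of $\sigma^{j+1}(r)$, then
  $p=\sigma^j(1)^b\,\tilde p$, where $b\ge 0$ and $\tilde pa$ is a prefix of
  the image of a letter under~$\sigma^j$. Set $t:=\ell(p)+y$ and
  $\tilde t:=\ell(\tilde p)+y$. Then $t=bu_{N+j}+\tilde t$, with
  $t<u_{N+j+1}$ and $\tilde t<u_{N+j}$. So the greedy algorithm gives
  $\phi(t)=bu_{N+j+1}+\phi(\tilde t)$, and the claim follows by induction.
  Applied to the prefixes of~$w$, it proves the proposition with
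  $c(a,y)=\phi(y)$.
\end{proof}

\subsection{The local form of a Mahler equation}

Fix a dilation $\phi$ and polynomials $A_0,\dots,A_d$. The next lemma says
that the equation looks the same at any two places where $w$ looks the same.

\begin{lemma}\label{lem:local}
  Let $0\le i\le d$.
  \begin{itemize}
  \item[a)] The difference $\phi^i(t)-T_d(n)$ is bounded, uniformly in $n$
    and in $t$ belonging to the $n$-th tile of level $d-i$.
  \item[b)] If $R$ is large enough then, for $n\ge R$, $0\le y<\ell_d(w_n)$
    and all~$g$,
    \[
      (A_i\Phi^ig)[T_d(n)+y]=\sum_z\gamma_z\, g[T_{d-i}(n)+z].
    \]
    Here $T_{d-i}(n)+z$ runs over $[n-R,n+R]_{d-i}$, and $\gamma_z\in K$
    depends only on $i$, $y$, $z$ and the word $w_{[n-R,n+R]}$.
  \end{itemize}
\end{lemma}
\begin{proof}
  Call a function of $(n,y)$ \emph{local} if, for some $R'$ and all
  $n\ge R'$, it depends only on $y$ and $w_{[n-R',n+R']}$. We claim that, for
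  fixed $i$ and~$j$, the function
  \[
    \phi^i(T_j(n)+y)-T_{i+j}(n),\qquad 0\le y<\ell_j(w_n),
  \]
  is local. For $i=1$, write $y=\ell(p)+y'$, where $pa$ is a prefix of
  $\sigma^j(w_n)$ and $0\le y'<\ell(a)$. The function equals
  $\ell_1(p)+c(a,y')$, so it is local. Hence $\phi(T_j(n)+y)$ lies in the
  $n'$-th tile of level $j+1$, where $n'-n$ is bounded, and both $n'-n$ and
  the position in that tile are local. The claim follows by induction on~$i$.

  A local function takes finitely many values, which gives~a). The term
  $g[t]$ contributes to $(A_i\Phi^ig)[T_d(n)+y]$ with the weight
  $A_i[T_d(n)+y-\phi^i(t)]$. By~a), this is zero unless $t$ lies in a tile of
  level $d-i$ whose index is at bounded distance from~$n$. Now the claim
  gives~b).
\end{proof}

For $J=[m,m')$, we write $J^-:=[m+R,m'-R)$. Thus the values of $A_i\Phi^ig$
on $(J^-)_d$ depend only on those of $g$ on $J_{d-i}$.

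Suppose now that the $A_i$ are the coefficients of an equation as in
Definition~\ref{def:dilation}. Let $e$ be the least index with $A_e\ne0$, so
that $\phi^e$ is injective, and set
\[
  \delta:=d-e .
\]
Appending a zero coefficient if necessary, we assume $\delta\ge1$. The
equation relates the values of a solution on~$J_\delta$ to its values on
$J_0,\dots,J_{\delta-1}$. We fix $R\ge1$ large enough for both
Lemma~\ref{lem:local} and the following lemma.

\begin{lemma}\label{lem:unique}
  Let $R$ be large enough. Suppose that $A_e\Phi^eg$ vanishes on~$J_d$, and
  that $g$ vanishes on~$I_\delta$ for some interval $I\subset J$ of length at
  least~$R$. Then $g$ vanishes on $(J^-)_\delta$.
\end{lemma}
\begin{proof}
  Let $b:=\deg A_e$, and let $E$ be $J_d$ with its last $b$ points removed.
  By (R2), the series $\Phi^eg$ has order at most~$b$ on~$E$. If $R$ is
  large, Lemma~\ref{lem:local}\,a) shows that $\Phi^eg$ vanishes at $b$
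  consecutive points of $I_d\cap E$, and that $\phi^e$ maps $(J^-)_\delta$
  into~$E$. By (R1), $\Phi^eg$ vanishes on~$E$. As $\phi^e$ is injective, we
  have $g[t]=(\Phi^eg)[\phi^e(t)]$, and the lemma follows.
\end{proof}

\subsection{The blocks of a Mahler series}

The \emph{block} of $f$ on the $n$-th tile of level~$j$ is the vector
$(f[T_j(n)+y])_{0\le y<\ell_j(w_n)}$. Let $V_j(a)$ be the $K$-span of the
blocks of $f$ on all tiles of level~$j$ and type~$a$.

\begin{proposition}\label{prop:rank}
  If $f$ is $\phi$-Mahler, then $\dim V_j(a)=O(j)$ as $j\to\infty$.
\end{proposition}
\begin{proof}
  For each $n$ with $w_n=a$, form the tuple of the blocks of $f$ on the
  $n$-th tiles of levels $0,\dots,j$. Let $\Omega_j$ be the span of these
  tuples. It projects onto $V_j(a)$. So it suffices to show that, for
  $j\ge\delta$, the projection $\Omega_j\to\Omega_{j-1}$ has a kernel of
  bounded dimension.

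  If $w_n=a$, then the word $\sigma^{j-\delta}(a)$ occurs in~$w$ on the
  interval $J=[\pi^{j-\delta}(n),\pi^{j-\delta}(n+1))$, and
  $J_0,\dots,J_\delta$ are the $n$-th tiles of levels $j-\delta,\dots,j$. Fix
  one such~$J$. Given $(b_0,\dots,b_j)\in\Omega_j$ and $e\le i\le d$, let
  $g_i$ be the series obtained by writing $b_{j-i+e}$ on $J_{d-i}$ and zeros
  elsewhere. Then $\sum_{i\ge e}A_i\Phi^ig_i$ vanishes on $(J^-)_d$. Indeed,
  this condition is linear, and by Lemma~\ref{lem:local}\,b)
  and~\eqref{eq:Mahler} it holds for each generator of~$\Omega_j$.

  For an element of the kernel, we deduce that $A_e\Phi^eg_e$ vanishes on
  $(J^-)_d$. Suppose that, in addition, $g_e$ vanishes on the tiles of
  level~$\delta$ indexed by the first $2R$ and the last $2R$ elements of~$J$.
  Then $g_e=0$: this is clear if $|J|\le4R$, and otherwise it follows from
  Lemma~\ref{lem:unique} applied to~$J^-$. So the kernel has dimension at
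  most $4R\max_{b\in\cA}\ell_\delta(b)$.
\end{proof}

\section{Mahler series for independent dilations}\label{sec:several}

To prove Theorem~\ref{thm:main}, we consider a relation
\begin{equation}\label{eq:relation}
  Q_1f_1+\dots+Q_sf_s=Q_0,
\end{equation}
where the $Q_i$ are polynomials, $Q_1\cdots Q_s\ne0$, each $f_i$ is
$\phi_i$-Mahler, and the ratios $\lambda_1,\dots,\lambda_s$ are pairwise
multiplicatively independent. Any non-trivial linear relation takes this form
once we clear denominators and discard the zero terms. We must show that
$f_1$ is rational, and we may assume $s\ge2$. Fix an integer $H>0$ larger
than the degrees of all the~$Q_i$.

\subsection{The tiles of independent dilations}

Let $\hgt$ denote the absolute logarithmic Weil height. We use the following
form of Baker's theorem \cite{BW}. Let $\alpha_1,\alpha_2,\alpha_3$ be
positive elements of a real number field~$F$, and let $b_1,b_2,b_3$ be
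integers of absolute value at most~$B$, where $B\ge3$. If
$\Lambda:=\sum_ib_i\log\alpha_i$ is not zero, then
\begin{equation}\label{eq:Baker}
  \log|\Lambda|\ge-C_F\,\log B\,\prod_{i=1}^3\max(1,\hgt(\alpha_i)),
\end{equation}
where $C_F$ depends only on~$F$.

\begin{lemma}\label{lem:Baker}
  Consider two dilations with multiplicatively independent ratios $\lambda$
  and~$\lambda'$, and with length functions $\ell$ and~$\ell'$. Fix
  $C,\mu\ge1$, and let $P$ be large enough. Suppose that $\lambda^j$ and
  $\lambda'^{\,j'}$ lie between $P/C$ and~$CP$, and that $u$ and $u'$ are
  non-empty words of length at most $C(\log P)^\mu$. Then
  $\ell_j(u)\ne\ell'_{j'}(u')$.
\end{lemma}
\begin{proof}
  Suppose that equality holds. The positive number
  $\xi:=\kappa(u)/\kappa'(u')$ lies in $\Q(\lambda,\lambda')$, and
  $\hgt(\xi)=O(\log\log P)$. By~\eqref{eq:PF}, there is a fixed
  $\varepsilon>0$ such that
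  \[
    \Lambda:=\log\xi+j\log\lambda-j'\log\lambda'=O(P^{-\varepsilon}).
  \]
  If $\Lambda\neq0$, then \eqref{eq:Baker} gives
  $\log|\Lambda|\ge-O((\log\log P)^2)$, which is impossible for large~$P$.
  Hence $\xi=\lambda^{-j}\lambda'^{\,j'}$. Since $\lambda$ and $\lambda'$ are
  multiplicatively independent, Dirichlet's $S$-unit theorem shows that
  $(j,j')\mapsto\hgt(\lambda^{-j}\lambda'^{\,j'})$ is the restriction of a
  norm on~$\R^2$. So $\hgt(\xi)\gg\log P$, which is again impossible.
\end{proof}

\subsection{From a linear relation to local recurrences}

\begin{proposition}\label{prop:seed}
  Assume~\eqref{eq:relation}. Let $\nu\ge1$ and $\mu:=s(\nu+2)+3$. If the
  integer $P$ is large enough, then every interval $I\subset\N$ of length at
  least $P(\log P)^\mu$ contains a subinterval of length~$P$ on which each
  $f_i$ has order at most $P/(\log P)^\nu$.
\end{proposition}
\begin{proof}
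  We may assume $|I|=\lceil P(\log P)^\mu\rceil$. The constants below depend
  neither on $P$ nor on~$I$. For each~$i$, take the least level at which all
  tiles of~$\phi_i$ have length at least $12sP$, and call the tiles of this
  level \emph{$i$-tiles}. They have length at most $CP$ for some
  constant~$C$. By Proposition~\ref{prop:rank}, the blocks of $f_i$ on the
  $i$-tiles of a given type span a space of dimension at most~$r$, where
  $r=O(\log P)$. Set $\Delta:=\lfloor P/(\log P)^{\nu+2}\rfloor$.

  We first choose many positions at which the tiles are placed in almost the
  same way. Call $t$ \emph{good} if $[t-P,t+2P)$ is contained in~$I$ and, for
  each~$i$, in a single $i$-tile. At most $|I|/4+3(s+1)P$ points of~$I$ are
  not good. So there are $\gg(\log P)^\mu$ good points at mutual distance
  greater than~$CP$. Let $X_i(t)$ be the first point of the $i$-tile
  containing~$t$. Classify our points by the types of their $s$ tiles and by
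  the $s$ integers $\lfloor(t-X_i(t))/\Delta\rfloor$. There are
  $O((\log P)^{s(\nu+2)})$ classes, so one class $S$ satisfies
  \[
    |S|\gg(\log P)^3 .
  \]
  There are integers $Y_i$ such that, for $t\in S$,
  \[
    X_i(t)=t-Y_i+\eta_i(t)\qquad\text{with}\quad 0\le\eta_i(t)<\Delta .
  \]
  For $i\ne k$, the map $\eta_i-\eta_k$ is injective on~$S$. Otherwise we
  would have $X_i(t')-X_i(t)=X_k(t')-X_k(t)$ for some $t<t'$ in~$S$. Each
  side is the total length of at least one and at most $O((\log P)^\mu)$
  tiles, and this contradicts Lemma~\ref{lem:Baker}.

  Next we express~\eqref{eq:relation} in terms of blocks. For $t\in S$, let
  $v_i(t)\in K^\Z$ be the block of~$f_i$ on the $i$-tile containing~$t$,
  placed so as to start at position $-Y_i$, and extended by zeros. The
  $v_i(t)$ with $t\in S$ span a space $V_i$ of dimension at most~$r$, and
  \begin{equation}\label{eq:window}
    \bigl(x^{\eta_i(t)}v_i(t)\bigr)[z]=f_i[t+z]
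    \qquad\text{for } -P\le z<2P .
  \end{equation}
  Consider the free $K[x]$-module $E:=K[x]\otimes_K(V_1\oplus\dots\oplus V_s)$,
  where the direct sum is external. Its rank is at most~$sr$. The inclusions
  $V_i\subset K^\Z$ define a $K[x]$-linear map $\mathrm{ev}:E\to K^\Z$. Set
  \[
    b_t:=\sum_{i=1}^sQ_i\,x^{\eta_i(t)}\otimes v_i(t)\in E .
  \]
  The coordinates of $b_t$ have degree at most $2\Delta$. By
  \eqref{eq:relation} and~\eqref{eq:window}, the sequence $\mathrm{ev}(b_t)$
  vanishes on $[-P+H,2P)$.

  Let $\bar E$ be the quotient of $K(x)\otimes_{K[x]}E$ by the $K(x)$-span of
  all the~$b_t$, and let $\bar v_i(t)$ be the image of $1\otimes v_i(t)$
  in~$\bar E$. We claim that, for some $t\in S$, all the $\bar v_i(t)$ are
  zero. Fix a basis of~$\bar E$, and let $\val$ denote the least order at
  $x=0$ of the coordinates of a vector, with $\val(0)=\infty$. Non-zero
  vectors with distinct valuations are linearly independent over~$K$. So
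  $\val$ takes at most $r$ finite values on the image of each~$V_i$. Now we
  have
  \[
    \sum_{i=1}^sQ_i\,x^{\eta_i(t)}\,\bar v_i(t)=0 .
  \]
  If the terms are not all zero, then two of them have the same finite
  valuation. That is, for some $i\ne k$,
  \[
    \eta_i(t)-\eta_k(t)=\val\bigl(Q_k\bar v_k(t)\bigr)
                       -\val\bigl(Q_i\bar v_i(t)\bigr).
  \]
  For given $i$ and~$k$, the right side takes at most $r^2$ values. By
  injectivity, at most $s^2r^2=O((\log P)^2)$ elements of $S$ satisfy such an
  equality. As $|S|\gg(\log P)^3$, the claim follows.

  Fix such a~$t$, and fix~$i$. Then $1\otimes v_i(t)$ is a $K(x)$-linear
  combination of at most $sr$ independent vectors~$b_{t'}$. Cramer's rule
  gives an identity
  \[
    Q\otimes v_i(t)=\sum_{t'}C_{t'}b_{t'}
  \]
  in~$E$, where $Q\ne0$ and the $C_{t'}$ are polynomials of degree at most
  $2sr\Delta$. Note that $2sr\Delta=O(P/(\log P)^{\nu+1})$. Multiply by
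  $x^{\eta_i(t)}$ and apply~$\mathrm{ev}$. The right side vanishes on
  $[0,2P)$. So, by~\eqref{eq:window}, $Qf_i$ vanishes on $[t,t+2P)$. By (R2),
  $f_i$ has order at most $P/(\log P)^\nu$ on $[t,t+P)$.
\end{proof}

The saving in Proposition~\ref{prop:seed} is small. However, it is available
at every large scale, and so the statement improves itself.

\begin{proposition}\label{prop:bounded}
  Assume~\eqref{eq:relation}. There is an integer $D\ge1$ such that each
  $f_i$ is locally of order~$D$.
\end{proposition}
\begin{proof}
  Let $\mu_0:=3s+3$. Choose $D\ge4$ such that Proposition~\ref{prop:seed}
  holds with $\nu=1$ for all $P\ge D$. Now apply that proposition with
  $\nu=\mu_0+1$ and any large~$P$. Every sufficiently long interval contains
  an interval $I$ of length~$P$ on which $f_i$ agrees with a sequence~$h$
  whose least order $D'$ is at most $P/(\log P)^{\mu_0+1}$.

  Suppose that $D'>D$. Since $2D'(\log 2D')^{\mu_0}\le P$, we can apply the
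  case $\nu=1$ inside~$I$, with $2D'$ in place of~$P$. So $h$ agrees at $2D'$
  consecutive integers with a sequence of order at most $2D'/\log(2D')<D'$.
  By (R1) the two sequences are equal, which contradicts the minimality
  of~$D'$. Hence $D'\le D$.
\end{proof}

\subsection{From one scale to the next}\label{sec:propagation}

In this section we work with a single dilation~$\phi$, and we use the
notation of Section~\ref{sec:one}. If $h$ has finite order, then $\Phi h$
need not be rational. Nevertheless such series satisfy an analogue of~(R1).

\begin{lemma}\label{lem:zero}
  Given polynomials $A_0,\dots,A_d$ and an integer $D\ge1$, there is an
  integer~$L$ with the following property. Let $h_0,\dots,h_d$ have order at
  most~$D$. If $\sum_iA_i\Phi^ih_i$ vanishes on~$I_d$ for some interval
  $I\subset[R,\infty)$ of length~$L$, then it vanishes on $[T_d(R),\infty)$.
\end{lemma}
\begin{proof}
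  Let $W_i$ be the span of the translates of~$h_i$, and let
  $W:=W_0\oplus\dots\oplus W_d$. Then $\dim W\le N:=(d+1)D$. For an interval
  $I\subset[R,\infty)$, set
  \[
    W(I):=\Bigl\{(g_i)\in W:\ \sum_iA_i\Phi^ig_i
                 \text{ vanishes on } I_d\Bigr\}.
  \]
  This subspace decreases as $I$ grows. For $p\in\Z^{d+1}$, let $S_p$ be the
  automorphism of $W$ which acts on $W_i$ as~$x^{-p_i}$. Suppose that
  $w_{[m-R,m+l+R)}=w_{[m'-R,m'+l+R)}$. Then Lemma~\ref{lem:local}\,b) gives
  \begin{equation}\label{eq:translate}
    S_p\,W([m',m'+l))=W([m,m+l)),
    \quad\text{where}\quad p_i=T_{d-i}(m')-T_{d-i}(m).
  \end{equation}
  In particular these two spaces have the same dimension.

  Let $z^-(l)$ and $z^+(l)$ be the least and the greatest dimension of $W(I)$
  for $|I|=l$. By uniform recurrence, there are integers $1=L_0<L_1<\cdots$
  such that each factor of $w$ of length $L_{k+1}+2R$ contains all factors of
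  length $L_k+2R$. They depend only on $w$ and~$R$, and we have
  \[
    z^+(L_{k+1})\le z^-(L_k)\le z^+(L_k)\le N .
  \]
  So $z^+(L_k)=z^+(L_{k+2})$ for some $k\le2N$, and then
  $z^-(L_{k+1})=z^+(L_k)$. It follows that all the spaces $W(I)$ with
  $L_k\le|I|\le L_{k+1}$ have the same dimension. Therefore, for every
  $m\ge R$,
  \[
    W([m,m+L_k))=W([m,m+L_k+1))=W([m+1,m+1+L_k)).
  \]
  Thus $W(I)$ is the same space for all $I$ of length~$L_k$, and we can take
  $L:=L_{2N}$.
\end{proof}

For the rest of Section~\ref{sec:propagation}, let $f$ be a $\phi$-Mahler
series which is locally of order~$D$. Call an interval $J$ \emph{tame} if $f$
has order at most~$D$ on each of $J_0,\dots,J_{\delta-1}$. We write $J^{--}$
for $(J^-)^-$.

\begin{lemma}\label{lem:step}
  There is $N_1>4R$ such that, if $J=[m,m')$ is tame and $|J|\ge N_1$, then
  $[\pi(m+2R),\pi(m'-2R))$ is tame.
\end{lemma}
\begin{proof}
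  By~\eqref{eq:tau}, it suffices to show that $f$ has order at most $D$ on
  $(J^{--})_\delta$. Let $L$ be given by Lemma~\ref{lem:zero}. Since $f$ is
  locally of order~$D$, if $N_1$ is large then $J^-$ contains an interval~$I$
  of length $L+2R$ such that $f$ agrees on $I_\delta$ with a sequence $h_e$
  of order at most~$D$. For $e<i\le d$, let $h_i$ be a sequence of order at
  most~$D$ which agrees with $f$ on~$J_{d-i}$.

  By~\eqref{eq:Mahler}, the series $\sum_{i\ge e}A_i\Phi^ih_i$ vanishes on
  $(I^-)_d$. By Lemma~\ref{lem:zero}, it vanishes on all of $(J^-)_d$.
  Subtracting it from~\eqref{eq:Mahler}, we see that $A_e\Phi^e(f-h_e)$
  vanishes on $(J^-)_d$. As $f-h_e$ vanishes on~$I_\delta$,
  Lemma~\ref{lem:unique} shows that it vanishes on $(J^{--})_\delta$.
\end{proof}

Let $\cO$ be the union of the open real intervals $X\subset(0,\infty)$ such
that, for all large~$k$, the series $f$ has order at most $D$ on the integers
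of $\lambda^kX$. The set $\cO$ is open, and $\lambda\cO=\cO$.

\begin{proposition}\label{prop:O}
  The set $\cO$ has the following properties.
  \begin{itemize}
  \item[a)] It is dense in $(0,\infty)$.
  \item[b)] Let $X\subset(0,\infty)$ be an open real interval. Suppose that,
    for infinitely many $k\in\N$, the series $f$ has order at most $D$ on
    each of $\lambda^kX,\dots,\lambda^{k+\delta-1}X$. Then $X\subset\cO$.
  \item[c)] If $\cO=(0,\infty)$, then $f$ is rational.
  \end{itemize}
\end{proposition}
\begin{proof}
  Let $\bar\kappa:=\max_a\kappa(a)$, $c_0:=2R\bar\kappa\lambda/(\lambda-1)$
  and $c_1:=c_0+N_1\bar\kappa$. We first show that
  \begin{equation}\label{eq:cone}
    \text{if $[m,m')$ is tame and $\tau(m)+c_1<\xi<\tau(m')-c_1$, then
    $\xi\in\cO$.}
  \end{equation}
  Set $m_0:=m$, $m'_0:=m'$, $m_{k+1}:=\pi(m_k+2R)$ and
  $m'_{k+1}:=\pi(m'_k-2R)$. By~\eqref{eq:tau},
  $\tau(m_{k+1})\le\lambda(\tau(m_k)+2R\bar\kappa)$, and there is a similar
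  lower bound for $\tau(m'_{k+1})$. Summing a geometric series gives
  \[
    \tau(m_k)\le\lambda^k(\tau(m)+c_0)
    \quad\text{and}\quad
    \tau(m'_k)\ge\lambda^k(\tau(m')-c_0).
  \]
  In particular $m'_k-m_k\ge N_1$ at each stage. So the construction can be
  continued, and every $[m_k,m'_k)$ is tame by Lemma~\ref{lem:step}. Hence
  $f$ has order at most $D$ on $[T_0(m_k),T_0(m'_k))$. As $m_k\to\infty$ and
  $T_0(n)\sim\tau(n)$, this proves~\eqref{eq:cone}.

  a) Let $X\subset(0,\infty)$ be an open real interval. The indices $n$ with
  $\tau(n)\in\lambda^kX$ form an interval whose length tends to infinity
  with~$k$. Using the fact that $f$ is locally of order~$D$ once for each of
  the levels $0,\dots,\delta-1$, we find inside it a tame interval which is
  as long as we wish. By~\eqref{eq:cone}, $\cO$ meets $\lambda^kX$, and so it
  meets~$X$.

  b) Let $\xi_1<\xi<\xi_2$ be points of~$X$, and take a large $k$ as in the
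  hypothesis. Choose $m$ and~$m'$ with $\tau(m)=\lambda^k\xi_1+O(1)$ and
  $\tau(m')=\lambda^k\xi_2+O(1)$. By~\eqref{eq:tau}, we have
  $[m,m')_j\subset\lambda^{k+j}X$ for $0\le j<\delta$, so $[m,m')$ is tame.
  By~\eqref{eq:cone}, $\lambda^k\xi\in\cO$, and so $\xi\in\cO$.

  c) The real interval $[1,\lambda]$ is covered by finitely many of the
  intervals $X$ that define~$\cO$. Hence $f$ has order at most $D$ on
  $[t,t+2D]$ for all large~$t$. By (R1), the same sequence serves for $t$ and
  for $t+1$. So $f$ eventually agrees with one sequence of finite order.
\end{proof}

\subsection{From local recurrences to rationality}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Assume~\eqref{eq:relation}. Let $D$ be given by
  Proposition~\ref{prop:bounded}, and set $D_1:=(s-1)D+H$. Suppose that
  $f_2,\dots,f_s$ have order at most $D$ on an interval $[p,q)\subset\N$, and
  let $Q$ be the product of the corresponding polynomials.
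  By~\eqref{eq:relation}, $QQ_1f_1$ vanishes on $[p+D_1,q)$. So by~(R2),
  \begin{equation}\label{eq:transfer}
    \text{$f_1$ has order at most $D_1$ on $[p+D_1,q-D_1)$.}
  \end{equation}
  For $i\ge2$, let $\cO_i$ be the set defined in
  Section~\ref{sec:propagation} by $\phi_i$, $f_i$ and~$D$. Let $\cO_1$ be
  the set defined by $\phi_1$, $f_1$ and~$D_1$, and let $\delta$ refer to the
  equation of~$f_1$. By Proposition~\ref{prop:O}\,c), it suffices to show
  that every $\xi>0$ belongs to~$\cO_1$.

  Consider the circles $G_i:=\R_{>0}/\lambda_i^{\Z}$ for $i\ge2$. Let $G$ be
  the closure in $G_2\times\dots\times G_s$ of the group generated by the
  diagonal image of~$\lambda_1$. Since $\lambda_1$ and $\lambda_i$ are
  multiplicatively independent, the projection $G\to G_i$ is onto. It is
  therefore open, as $G$ is a compact group. By
  Proposition~\ref{prop:O}\,a), the set
  \[
    \{\zeta\in G_i:\ \zeta\lambda_1^j\xi\in\cO_i
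      \text{ for } 0\le j<\delta\}
  \]
  is open and dense in~$G_i$. So its preimage is open and dense in~$G$.
  Choose a point in the intersection of these $s-1$ preimages, and represent
  it by positive reals $\zeta_2,\dots,\zeta_s$.

  Every point of the compact group $G$ is a limit of powers $\lambda_1^k$
  with $k\to+\infty$. So along some sequence $k\to+\infty$ we have
  \[
    \lambda_1^k=\lambda_i^{k_i}\zeta_i\,(1+o(1))\qquad(2\le i\le s),
  \]
  with integers $k_i\to+\infty$. By the definition of the sets~$\cO_i$, there
  is an open real interval $X$ containing~$\xi$ such that $f_2,\dots,f_s$
  have order at most~$D$ on $\lambda_1^{k+j}X$, for $0\le j<\delta$ and all
  large $k$ in our sequence. After we shrink $X$ slightly,
  \eqref{eq:transfer} shows that $f_1$ has order at most $D_1$ on these
  intervals. By Proposition~\ref{prop:O}\,b), $\xi\in\cO_1$.
\end{proof}

Together with Proposition~\ref{prop:Pisot}, this proves
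Theorem~\ref{thm:Pisot}.

\section{Rational and D-finite solutions}\label{sec:rational}

\subsection{The series which are both $k$-Mahler and Z-Mahler}

Every rational series $f=p/q$ is $k$-Mahler, since
$q(x)p(x^k)f(x)=p(x)q(x^k)f(x^k)$. Also, $k$ and the golden ratio are
multiplicatively independent. So Theorem~\ref{thm:kZ} follows from
Theorem~\ref{thm:main} and the next proposition.

\begin{proposition}\label{prop:rational}
  Let $\phi=\pi$ be a dilation as in Example~\ref{ex:DT}, with irrational
  ratio~$\lambda$. A rational series $f$ is $\phi$-Mahler if and only if all
  its poles are roots of unity.
\end{proposition}
\begin{proof}
  Note that here $T_j=\phi^j$. Write $f$ as the sum of a polynomial
  and~$h^+$, where $h$ has finite order.

  Suppose first that the poles are roots of unity, so that $(1-x^M)^qh=0$ for
  some $M,q\ge1$. For $a\in\cA$, $j\ge0$ and $0\le y<\ell_j(a)$, set
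  \[
    f_{a,j,y}:=\sum_{n:\,w_n=a}f[T_j(n)+y]\,x^n .
  \]
  We claim that these series span a space of finite dimension over~$K$. We
  have $T_j(n)=\sum_bn_b\ell_j(b)$, where $n_b$ counts the letter $b$ in
  $w_{[0,n)}$. The function $(n_b)\mapsto h[\sum_bn_b\ell_j(b)+y]$
  on~$\Z^{\cA}$ is annihilated by $(1-x^M)^q$ in each variable, because
  $1-x^M$ divides $1-x^{M\ell_j(b)}$. So it lies in a fixed space of finite
  dimension. The polynomial part of~$f$ contributes only polynomials of
  bounded degree, as $T_j(n)\ge n$. This proves the claim.

  Let $g_1,\dots,g_r$ span this space, and let $i+j=r$. We have
  $\phi^i(T_j(n)+y)=\phi^r(n)+|\sigma^i(p)|$, where $p$ is the prefix of
  length~$y$ of $\sigma^j(w_n)$. So $\Phi^if$ is a $K[x]$-linear combination
  of the series $\Phi^rf_{a,j,y}$, and hence of $\Phi^rg_1,\dots,\Phi^rg_r$.
  The $r+1$ series $f,\Phi f,\dots,\Phi^rf$ are therefore linearly dependent
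  over~$K[x]$, and $f$ is $\phi$-Mahler.

  For the converse we may assume that $K$ is algebraically closed. A sequence
  $g$ of finite order is a finite sum of components $g_\alpha$, with
  $\alpha\in K^*$, where $g_\alpha$ is annihilated by a power of
  $1-\alpha x$. Let $g^\sharp$ be the sum of the components for which
  $\alpha$ is not a root of unity. We claim that, for any polynomials $A_i$
  and sequences $h_i$ of finite order,
  \begin{equation}\label{eq:separate}
    \text{if $\textstyle\sum_iA_i\Phi^ih_i$ is a polynomial, then so is each
    $A_i\Phi^ih_i^\sharp$.}
  \end{equation}

  We use the notation of the proof of Lemma~\ref{lem:zero}. By that lemma,
  the spaces $W(I)$ with $|I|=L$ are all equal to the space $W^0$ of those
  $(g_i)\in W$ for which $\sum_iA_i\Phi^ig_i$ is a polynomial. Apply
  \eqref{eq:translate} with $m=R$, $l=L$, and the infinitely many
  possible~$m'$. Let $\Gamma\subset\Z^{d+1}$ be the group generated by the
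  resulting vectors~$p$. Then $W^0$ is invariant under the commuting
  operators $S_p$, $p\in\Gamma$. So it is the sum of its intersections with
  their joint generalised eigenspaces. On the $\alpha$-component of~$W_i$,
  the only eigenvalue of $S_p$ is~$\alpha^{p_i}$.

  No positive power of $\lambda$ is rational, since $\lambda$ has other
  conjugates and they have smaller modulus. For $k\ne i$, the ratio $p_i/p_k$
  tends to the irrational number $\lambda^{k-i}$ as $m'\to\infty$,
  by~\eqref{eq:tau}. So it is not constant, and $\Gamma$ contains a vector
  with $p_k=0\ne p_i$. Suppose that $\alpha$ is not a root of unity and that
  $\alpha^{p_i}=\alpha'^{\,p_k}$ for all $p\in\Gamma$. It follows that $k=i$,
  and then that $\alpha'$ is not a root of unity. Hence $W_i^\sharp$ is a sum
  of joint generalised eigenspaces of~$W$, and the projection onto it
  preserves~$W^0$. This proves~\eqref{eq:separate}.

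  Now let $f\ne0$ satisfy~\eqref{eq:Mahler}. Then $A_i\ne0$ for some $i\ge1$.
  By~\eqref{eq:separate}, $A_i\Phi^ih^\sharp$ is a polynomial, so
  $\Phi^ih^\sharp$ is rational. Thus $\Phi^ih^\sharp-g^+$ is a polynomial for
  some $g$ of finite order. Applying~\eqref{eq:separate} to this expression,
  we see that $\Phi^ih^\sharp$ is itself a polynomial. As $\phi$ is
  injective, $h^\sharp=0$.
\end{proof}

\begin{remark}
  The elimination in the first half of this proof follows the one used
  in~\cite{CY} for Z-regular series. It only needs the series $f_{a,j,y}$ to
  span a space of finite dimension, which is true when the coefficients
  of~$f$ are a coding of~$w$. So Theorem~\ref{thm:main} contains Durand's
  theorem for primitive substitutions~\cite{Durand-1998}, as well as the
  theorem of Adamczewski and Bell. Its proof uses neither.
\end{remark}

\subsection{D-finite solutions}

\begin{proof}[Proof of Theorem~\ref{thm:Dfinite}]
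  Define $\theta$ on $K^\Z$ by $(\theta g)[t]:=t\,g[t]$. A D-finite series
  $f$ is annihilated by an operator $\cL=\sum_{k=0}^q\theta^kB_k$, where the
  $B_k$ are polynomials of degree at most~$C$, say, and $B:=B_q\ne0$. We have
  \[
    B^{N+1}\theta=\bigl(\theta B-(N+1)xB'\bigr)B^N ,
  \]
  where $B'$ is the derivative of~$B$. Consequently, if $M$ is a $K$-linear
  combination of the operators $\theta^lB_k$ with $l\le q$, then
  \begin{equation}\label{eq:commute}
    B^{N+q}M=\tilde MB^N,
  \end{equation}
  where $(\tilde Mg)[t]$ is a linear function of the values of $g$ on
  $[t-(q+1)C,t]$.

  Fix a letter $a$ and a large~$j$. Set $P:=\ell_j(a)$ and $V:=V_j(a)$, and
  view blocks as sequences supported on $[0,P)$. By
  Proposition~\ref{prop:rank}, $r:=\dim V=O(j)$. Write
  \[
    M(X):=\sum_k(\theta+X)^kB_k=\sum_{k=0}^qX^kM_k,
  \]
  so that $M_q=B$. We regard $M(X)$ as a linear map from $V$ to $K^{[C,P)}$,
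  depending polynomially on~$X$. If $v$ is the block of $f$ on a tile of
  level~$j$ and type~$a$ starting at~$T$, then $M(T)v=0$. There are
  infinitely many such~$T$, and they are distinct in~$K$. Choose a large one
  at which $M(X)$ has its generic rank. By Cramer's rule, there is
  $v(X)=\sum_{b=0}^{qr}v_bX^b$, with $v_b\in V$, such that $M(X)v(X)=0$ and
  $v(T)=v$. Setting $v_b=0$ for $b>qr$, we obtain
  \[
    Bv_b=-\sum_{k<q}M_kv_{b+q-k}\qquad\text{on } [C,P).
  \]
  By~\eqref{eq:commute} and descending induction on~$b$, the sequence
  $B^Nv_b$ vanishes on $[(N+1)C,P)$ whenever $N\ge(q+1)(qr+1-b)$. Take
  $N:=(q+1)(qr+1)=O(j)$. Then $B^Nv$ vanishes on $[(N+1)C,P)$.

  Since $P$ grows exponentially with~$j$, (R2) shows that $f$ agrees with a
  sequence $h$ satisfying $B^Nh=0$ on an interval $I\subset[T,T+P)$ of length
  at least $P/2$. The sequence $\cL h$ is annihilated by $B^{N+q}$,
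  by~\eqref{eq:commute}, and it vanishes on all but the first $C$ points
  of~$I$. So $\cL h=0$ by~(R1). Now $\cL(f-h)=0$ is a recurrence with
  polynomial coefficients. As $T$ is large, its leading coefficient does not
  vanish beyond~$T$. Since $f-h$ vanishes on~$I$, it vanishes from there on,
  and $f$ is rational. The last statement holds because algebraic series are
  D-finite.
\end{proof}

\begin{example}
  Let $f\in\Q[[x]]$ be the solution of the Z-Mahler equation
  $(1-x)f=\Phi(f)$ with constant term~$1$. It is shown in \cite{CY} that its
  coefficients grow faster than any polynomial, so that it is not Z-regular.
  By Proposition~\ref{prop:rational} it is not rational. Hence it is not
  $k$-Mahler for any~$k$, it is not Mahler for the Tribonacci numeration, and
  it is not D-finite.
\end{example}

\section*{Conclusion}

Several questions remain. For integer bases and algebraic coefficients,
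irrational Mahler series in independent bases are algebraically independent
\cite{ADHW,AF-disjoint}. For dilations we have proved only linear
independence. Our method compares short windows of coefficients, and a
coefficient of a Cauchy product is not determined by such windows. Is an
irrational Z-Mahler series always algebraically independent from an
irrational $k$-Mahler series, in characteristic zero?

In base~$k$, each coordinate of a solution of a Mahler system satisfies a
scalar equation. We do not know whether this is true for~Z, and
Lemma~\ref{lem:step} uses the scalar form. Does Theorem~\ref{thm:main} hold
for systems?

Finally, Lemma~\ref{lem:zero} rests on uniform recurrence. In view of
\cite{Durand-2011}, one may ask whether Theorem~\ref{thm:main} extends to
substitutions which are not primitive.

\end{document}
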